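\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\essinf}{ess\,inf}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\inn}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ri}{\mathcal{I}}
\newcommand{\Ss}{\mathcal{S}}

\begin{document}

\title{Riesz potentials, $A_1$ weights, and quasiconformal Jacobians}
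\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $p$th power of a Riesz potential of order $\gamma$ in $\R^n$ is shown to be comparable to a quasiconformal Jacobian whenever $0<p<n/(n-\gamma)$, and also at the endpoint if the measure is doubling. Both ranges are sharp, and the case $p=1$ answers a question of Kovalev, Maldonado and Wu. The same conclusion holds for every $A_1$ weight whose logarithm has some scale-invariant fractional smoothness. As an application, we characterize the sets that a quasiconformal mapping can snowflake with a given exponent.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$ and $0<\gamma<n$. A nonzero positive Radon measure $\mu$ on $\R^n$ has the Riesz potential
\[
\Ri_\gamma\mu(x)=\int_{\R^n}\abs{x-z}^{\gamma-n}\,d\mu(z).
\]
We say that a weight $w$ is \emph{comparable to a quasiconformal Jacobian} if there are a $K$-quasiconformal mapping $f\colon\R^n\to\R^n$ and a constant $C$ such that $C^{-1}w\le J_f\le Cw$ a.e., where $J_f=\det Df$. We refer to $K$ and $C$ as \emph{the constants}.

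Kovalev, Maldonado and Wu \cite[Theorem~1.1]{KMW} proved that $(\Ri_{n-1}\mu)^n$ has this property if $\mu$ is doubling and $\Ri_{n-1}\mu\not\equiv\infty$. They asked whether $\Ri_\gamma\mu$ itself has it for all $\gamma$ and all $\mu$ \cite[Question~2.9]{KMW}. Our first theorem settles the matter for every order and every positive power.

\begin{theorem}\label{riesz}
Let $0<\gamma<n$ and $p>0$, and suppose that $\Ri_\gamma\mu\not\equiv\infty$. Then $(\Ri_\gamma\mu)^p$ is comparable to a quasiconformal Jacobian if and only if it is an $A_\infty$ weight. This is the case
\begin{enumerate}[(i)]
\item for every $\mu$ if $p<n/(n-\gamma)$, with constants depending only on $n,\gamma,p$;
\item for every doubling $\mu$ if $p=n/(n-\gamma)$, with constants depending only on $n$, $\gamma$ and the doubling constant.
\end{enumerate}
The conclusion of \textup{(i)} fails for some $\mu$ if $p\ge n/(n-\gamma)$, and for some doubling $\mu$ if $p>n/(n-\gamma)$.
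\end{theorem}

Part (i) with $p=1$ answers the question affirmatively. The result of \cite{KMW} just quoted is part (ii) with $\gamma=n-1$, and \cite[Lemma~4.1]{KM} is part (i) with $\gamma>n-1$ and $p=n$. The mappings in \cite{KMW} are moreover $\delta$-monotone. That property has to be given up here (Remark~\ref{mono}).

The problem of describing quasiconformal Jacobians up to bounded factors goes back to David and Semmes \cite{DS90}; see \cite{BHS04,DPT} for surveys. The strong $A_\infty$ condition is necessary but not sufficient \cite{Se96,La02}. Positive results are known for exponentials of logarithmic potentials \cite{BHS08,Wa}. Recall that $w\in A_1$ if $w_B\le C\essinf_Bw$ for every ball $B$, where $w_B$ is the average over $B$. Such weights are realized by embeddings into Euclidean spaces of higher dimension \cite{Se93}, but Bishop \cite{Bi} found an $A_1$ weight in the plane that is not comparable to a quasiconformal Jacobian. We show that any amount of fractional smoothness rules out this phenomenon.

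\begin{theorem}\label{main}
Let $w\in A_1(\R^n)$, $n\ge2$. Suppose that there are $\alpha\in(0,1]$ and $C_w$ such that
\begin{equation}\label{smooth}
\frac1{\abs B}\int_B\abs{\log w(x+h)-\log w(x)}\,dx\le C_w\Big(\frac{\abs h}{r}\Big)^{\alpha}
\end{equation}
for every ball $B$ of radius $r$ and all $\abs h\le r$. Then $w$ is comparable to a quasiconformal Jacobian. The constants depend only on $n,\alpha,C_w$ and the $A_1$ constant of $w$.
\end{theorem}

Every $A_1$ weight satisfies \eqref{smooth} with $\alpha=0$, so by Bishop's example the hypothesis $\alpha>0$ cannot be dropped. Applying Theorem~\ref{main} to distance functions gives a sharp embedding theorem, in which $\dim_A$ is the Assouad dimension.

\begin{corollary}\label{snow}
Let $\varnothing\ne E\subset\R^n$, $n\ge2$, and $0<\vartheta<1$. There is a quasiconformal mapping $f\colon\R^n\to\R^n$ with $\abs{f(x)-f(y)}\approx\abs{x-y}^\vartheta$ for all $x,y\in E$ if and only if $\dim_AE<\vartheta n$.
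\end{corollary}

In particular, $(\R^k,\abs{\cdot}^\vartheta)$ admits a bi-Lipschitz embedding into $\R^n$ whenever $k<\vartheta n$. For $k=1$ this goes back to Assouad \cite{As83}, and David and Toro \cite{DT99} treated $n=k+1$ with $\vartheta$ close to $1$. See \cite{NR} for related quantitative problems.

Our mappings are infinite compositions of small deformations. Each one bends space, in the spirit of Nash's corrugations \cite{Na54}, and then stretches a small set in the direction that has so far been stretched least. The stretching uses a variant of the width functions of Alberti, Cs\"ornyei and Preiss \cite{ACP}. The bending is found in section~\ref{curves}, and the deformation is built in section~\ref{stretch} and iterated in section~\ref{nested}. Theorem~\ref{main} is proved in section~\ref{weights}, and Theorem~\ref{riesz} and Corollary~\ref{snow} in section~\ref{apps}.

\section{Curves that avoid a small set}\label{curves}

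We write $\abs E$ for the Lebesgue measure of a set and $N_rE$ for its closed $r$-neighborhood. For a matrix, $\abs A$ is the Hilbert--Schmidt norm and $\norm A$ is the operator norm. Also $(a\otimes b)z=\inn{b,z}a$. Points of $\R^n$ are sometimes written $(x',y)\in\R^{n-1}\times\R$.

The important feature of the following lemma is that $L$ does not depend on $h$.

\begin{lemma}\label{avoid}
Given $\beta,\eta\in(0,1)$, there are $L\ge1$ and $h_0>0$, depending only on $n,\beta,\eta$, with the following property. If $0<h<h_0$ and $E\subset\R^n$ is compact with $\abs{N_hE}\le h^\beta$, then there is an $L$-Lipschitz function $q\colon[0,1]\to\R^{n-1}$ such that $q(0)=q(1)=0$ and
\[
\abs{\{y\in[0,1]\colon (p(y)+q(y),y)\in E\}}\le\eta
\]
for every $1$-Lipschitz function $p\colon[0,1]\to\R^{n-1}$.
\end{lemma}

The proof sums Shannon entropies over scales, a device familiar from \cite{HS12}. Besides the basic properties of the entropy $H$ \cite[Ch.~2]{CT}, we use that $H(V)\le C+C\,\E\abs V$ for a random vector $V\in\Z^{n-1}$. This follows from Gibbs' inequality by comparison with the distribution proportional to $e^{-\abs v}$.

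\begin{proof}
Put $m=n-1$. Constants $C$ depend only on $n$. Let $M\ge2$ be a large integer, to be chosen at the end, and let $L=2M^2$. Define $N$ by $M^{-N}\le h<M^{1-N}$ and put $\kappa=M/\sqrt N$. We take $h$ so small that $\kappa\le1$.

\emph{Step $1$. A random function.}
To the $M$-adic intervals $I\subset[0,1]$ of generations $1,\dots,N$ attach independent vectors $Z_I$, uniformly distributed on $\{j/M\colon j\in\Z,\ \abs j\le M\}^m$. Let $q_k(y)=\kappa\dist(y,\partial I)Z_I$ for $y\in I$, $\abs I=M^{-k}$, and let $Q=q_1+\dots+q_N$. For a.e.\ $y$, the derivative $Q'(y)$ is a sum of $N$ independent centered vectors of length at most $C\kappa$. Hence $\E\abs{Q'(y)}^4\le CM^4$, and $G=Q'1_{\{\abs{Q'}>M^2\}}$ satisfies $\E\int_0^1\abs G^2\le C$. Since $\int_0^1Q'=0$, the function
\[
q(y)=Q(y)-\int_0^yG+y\int_0^1G
\]
is $L$-Lipschitz and vanishes at $0$ and $1$.

Suppose that the conclusion fails for each of the finitely many realizations of $q$, and choose a corresponding $p$. Subtract an integer vector from $p$ so that $\abs{p(0)}\le C$, and put $X=p+q$ and $Y=X-Q$. Then $\abs X,\abs Y\le CL$ and $\E\int_0^1\abs{Y'}^2\le C$. If $E_y$ denotes the slice of $E$ at height $y$, then
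\begin{equation}\label{bad}
\int_0^1\mathbb P\big(X(y)\in E_y+\Z^m\big)\,dy>\eta.
\end{equation}

\emph{Step $2$. Lower bound for the entropy.}
Let $\rho_k=\kappa M^{-k}$ and $[v]_k=\lfloor v/\rho_k\rfloor\in\Z^m$. Note that $[v]_{k+1}$ determines $[v]_k$. For $1\le k\le N$, $l\in\{k,k+1\}$ and a random function $V$, set
\[
S_{k,l}(V)=M^{-k}\int_0^1H\big(([V(y_i)]_l)_{0\le i<M^k}\big)\,d\omega,\qquad y_i=(i+\omega)M^{-k}.
\]
Let $\Delta_kV(y)=V(y+2M^{-k})-2V(y+M^{-k})+V(y)$, and let $\norm{\Delta_kV}_1$ be its $L^1$ norm on $[0,1-2M^{-k}]$. A sequence is determined by its first two terms and its second differences. Thus, if $\abs V\le CL$, subadditivity gives
\begin{equation}\label{up}
S_{k,l}(V)\le C+CM^{-k}\log N+C\rho_l^{-1}\E\norm{\Delta_kV}_1.
\end{equation}

We have $\norm{\Delta_kQ}_1\le C\rho_k$. Indeed, $\abs{q_j}\le C\rho_j$ for $j\ge k$, while for $j<k$ the function $\Delta_kq_j$ is bounded by $C\rho_k$ and vanishes off a set of measure $CM^{j-k}$. Next put $\varepsilon_k=M^k\E\norm{\Delta_kY}_1$. Extend $Y$ by constants outside $[0,1]$. Plancherel's theorem and the bound $\sum_k\min\{\abs{\xi M^{-k}}^2,\abs{\xi M^{-k}}^{-2}\}\le C$ give $\sum\varepsilon_k^2\le C\,\E\int\abs{Y'}^2\le C$. Hence $\sum_{k\le N}\varepsilon_k\le C\sqrt N$. As $M^{-k}/\rho_{k+1}=\sqrt N$, it follows from \eqref{up} that
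\begin{equation}\label{up2}
\sum_{k=1}^N\big(S_{k,k}(X)+S_{k,k+1}(Y)\big)\le CN.
\end{equation}

Now condition on all $q_j$ with $j\ne k$. The vectors $Q(y_i)$ become independent. Each is uniformly distributed on a grid of $(2M+1)^m$ points with spacing $\omega'\rho_{k+1}$, where $\omega'=\min\{\omega,1-\omega\}$. So each value of $[Q(y_i)]_{k+1}$ has probability at most $(M\omega')^{-m}$, and $S_{k,k+1}(Q)\ge m\log M-C$. Since $[Q]_{k+1}-[X]_{k+1}+[Y]_{k+1}$ takes at most $2^m$ values, we get
\[
S_{k,k+1}(X)\ge m\log M-C-S_{k,k+1}(Y).
\]
Subadditivity of conditional entropy gives
\[
S_{k,k+1}(X)-S_{k,k}(X)\le\int_0^1\big(H([X(y)]_{k+1})-H([X(y)]_k)\big)\,dy.
\]
Summing over $k$ and using \eqref{up2}, we obtain
\begin{equation}\label{low}
\int_0^1H([X(y)]_{N+1})\,dy\ge N(m\log M-C).
\end{equation}

\emph{Step $3$. Upper bound for the entropy.}
The grid cells of side $\rho_{N+1}=M^{-N}/\sqrt N$ have diameter at most $h$ when $N$ is large. The point $X(y)$ lies in one of at most $P=(CL/\rho_{N+1})^m$ cells. For $y$ outside a set of measure $h^{\beta/2}$, the slice $(N_hE)_y$ has measure at most $h^{\beta/2}$. For such $y$, at most $h^{\beta/2}P$ of these cells meet $E_y+\Z^m$, provided the constant in $P$ is large enough. Therefore
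\[
H([X(y)]_{N+1})\le\log2+\log P-\tfrac\beta2\log(1/h)\,\mathbb P\big(X(y)\in E_y+\Z^m\big).
\]
By \eqref{bad}, the left side of \eqref{low} is at most $N(m-\eta\beta/2)\log M+o(N)$ as $h\to0$ with $M$ fixed. This contradicts \eqref{low} if $\eta\beta\log M\ge4C$ and $h$ is small.
\end{proof}

\section{Stretching a small set}\label{stretch}

In this section we fix $\beta\in(0,1)$, $\eta\in(0,1/10]$ and $K\ge1$. Let $L$ be the constant of Lemma~\ref{avoid} for the parameters $\beta/16$ and $\eta$. The number $h>0$ is assumed small enough in terms of $n,\beta,\eta,K$, and
\begin{equation}\label{delta}
\delta=h^c,\qquad c=\beta/(200n).
\end{equation}
Constants in $O(\cdot)$ may depend on $n,\beta,\eta,K$.

\begin{lemma}\label{local}
Let $E\subset\overline B(0,1)$ be compact with $\abs{N_hE}\le h^{\beta/8}$. Let $A$ be a matrix with $\norm A,\norm{A^{-1}}\le K$, let $v$ be a unit vector, and let $\delta\le t\le a\le1$. There is a smooth diffeomorphism $\Phi$ of $\R^n$, equal to the identity outside $B(0,2)$, such that $\abs{\Phi-\id}\le\delta$, $\abs{D^2\Phi}\le\delta^4/h$, and at every point
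\[
A\,D\Phi\,A^{-1}=(I+v\otimes\xi)(I+\zeta\otimes v)+O(\delta).
\]
Here the vectors $\xi,\zeta$ depend on the point and satisfy
\[
\inn{\zeta,v}=0,\qquad\abs\zeta\le La,\qquad\abs\xi\le2t/a,\qquad-\eta t\le\inn{\xi,v}\le t,
\]
with $\inn{\xi,v}=(1-\eta)t$ at the points of $E$.
\end{lemma}

\begin{proof}
Replacing $A$ by its composition with a rotation, we may assume that $v$ is the last basis vector. Put $\lambda=\delta^2$, $\rho=h\delta^{-5}$ and $E^*=N_{4L\rho}(AE)$. A covering argument gives $\abs{N_hE^*}=O(\delta^{-5n}h^{\beta/8})$. For $i\in\Z$ the map $(x',y)\mapsto(x'/(a\lambda),y/\lambda-i)$ does not decrease distances and multiplies volume by at most $\delta^{-3n}$. By \eqref{delta}, Lemma~\ref{avoid} applies to the image of $E^*$, with exponent $\beta/16$.

Scale the resulting functions back and join them. We obtain an $La$-Lipschitz function $q\colon\R\to\R^{n-1}$ with $\abs q\le L\lambda$ and the following property. If
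\[
G=\{(x'-q(y),y)\colon(x',y)\in E^*\}
\]
and $p$ is $a$-Lipschitz, then $(p(y),y)\in G$ on at most the proportion $\eta$ of each interval $[i\lambda,(i+1)\lambda]$. Define
\[
\psi_0(x',y)=\sup\Big\{\int_{y_0}^{y_1}\big(1_G(p(s),s)-\eta\big)\,ds-(1-\eta)(y_1-y)\Big\},
\]
the supremum being over $y_1\ge\max\{y_0,y\}$ and $a$-Lipschitz $p$ with $p(y_1)=x'$. Then $0\le\psi_0\le2\lambda$. Prolonging a competitor by a segment of slope $a$ shows that $\psi_0$ is $a^{-1}$-Lipschitz in $x'$. For $s>0$ we have
\[
-\eta s\le\psi_0(x',y+s)-\psi_0(x',y)\le(1-\eta)s.
\]
For the upper bound, use the same competitor at both points. For the lower bound, prolong a competitor vertically to height $y+s$ if $y_1<y+s$. The same prolongation shows that the upper bound is attained when the segment from $(x',y)$ to $(x',y+s)$ lies in $G$.

Let $\bar q$ and $\psi$ be mollifications of $q$ and $\psi_0$ with radius $\rho$. If $(x',y)\in AE$, then the $\rho$-ball about $(x'-\bar q(y),y)$ lies in $G$, so $\partial_y\psi=1-\eta$ at that point. Let $\chi(z)=\chi_0(A^{-1}z)$, where $\chi_0$ is a fixed cutoff with values in $[0,1]$, supported in $B(0,2)$ and equal to $1$ on $B(0,3/2)$. For $z=(x',y)$ put
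\[
\Theta(z)=z-\chi(z)(\bar q(y),0),\qquad\Psi(z)=z+t\chi(z)\psi(z)v.
\]
Then $D\Theta=I+\zeta\otimes v+O(\lambda)$ with $\zeta=-\chi\,(\bar q',0)$, and $D\Psi=I+v\otimes\xi+O(\lambda)$ with $\xi=t\chi\nabla\psi$. Both maps have positive Jacobians and equal the identity off a compact set, so they are diffeomorphisms. They move points by $O(\lambda)$, and their second derivatives are $O(1/\rho)$. Thus $\Phi=A^{-1}\circ\Psi\circ\Theta\circ A$ has the required properties.
\end{proof}

For a bounded open set $\Omega$ let $d_\Omega=\dist(\cdot,\R^n\setminus\Omega)$. The next proposition raises the Jacobian on a small set by an amount of order $t$. Its adverse effects are of order $\eta t$, apart from one term that is controlled by the Jacobian.

\begin{proposition}\label{step}
There are $C_0=C_0(n)\ge1$, and $S,t_0>0$ depending only on $n,\beta,\eta$, with the following property. Let $\Omega$ be bounded and open, and let $\ell=rd_\Omega$ with $0<r\le1/100$. Suppose that
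\begin{enumerate}[(a)]
\item $g\colon\Omega\to\R^n$ is smooth, $J_g>0$, $\norm{Dg},\norm{(Dg)^{-1}}\le K$, and $\abs{D^2g}\le\delta/\ell$;
\item $t\colon\Omega\to[0,t_0]$ is locally Lipschitz and $\abs{\nabla t}\le\delta/\ell$;
\item $F\subset\Omega$ and $\abs{N_{h\ell(x)}(F\cap B(x,\ell(x)))}\le h^{\beta/4}\ell(x)^n$ for all $x\in\Omega$.
\end{enumerate}
Then there is a smooth diffeomorphism $\Phi$ of $\Omega$, with $\abs{\Phi-\id}\le\ell$ and equal to the identity near every zero of $t$, such that $\tilde g=g\circ\Phi$ satisfies $\abs{D^2\tilde g}\le\delta^3/(h\ell)$ and, at every point of $\Omega$,
\begin{gather}
\tfrac14t1_F-C_0\eta t-O(\delta)\le\log(J_{\tilde g}/J_g)\le C_0t+O(\delta),\label{det}\\
\abs{D\tilde g}^2\le(1+C_0\eta t)\abs{Dg}^2+StJ_g^{2/n}+O(\delta).\label{hs}
\end{gather}
\end{proposition}

\begin{proof}
Choose a locally finite family of balls $B=B(x_B,\ell(x_B))$ such that the balls $\frac12B$ cover $\Omega$ and the family splits into $m=m(n)$ classes, in each of which the balls $3B$ are disjoint. Put $t_B=t(x_B)$ and $A_B=Dg(x_B)$. Discard the balls with $t_B<10\delta$; on these $t=O(\delta)$. For each remaining ball we have $\frac23t\le t_B\le2t$ and $Dg=A_B+O(\delta)$ on $3B$. Let $v_B$ be a unit eigenvector for the least eigenvalue of $A_BA_B^T$. If $B$ is in class $i$, let
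\[
a_B=(L/\eta)^{m-i}\sqrt{t_B/\eta}.
\]
We take $t_0\le1/10$ so small that always $La_B\le1$.

Define $\Phi_1,\dots,\Phi_m$ successively. In each ball $2B$ of class $i$, let $\Phi_i$ be given by the rescaled Lemma~\ref{local}, with the data $A_B,v_B,t_B,a_B$ and with $E$ the closure of $\Phi_{i-1}\circ\dots\circ\Phi_1(F\cap\frac12B)$. Elsewhere $\Phi_i=\id$. The lemma applies by (c), because the earlier maps have derivatives $O(1)$ and move points by $O(\delta\ell)$. Let $\Phi=\Phi_m\circ\dots\circ\Phi_1$. All assertions other than \eqref{det} and \eqref{hs} follow from the construction and the chain rule.

Fix $x\in\Omega$ and write $t=t(x)$, $A=Dg(x)$. Then
\[
D\tilde g(x)=YA+O(\delta),\qquad Y=Y_m\cdots Y_1,\qquad Y_i=(I+v_i\otimes\xi_i)(I+\zeta_i\otimes v_i),
\]
where we omit $Y_i$ if $x$ lies in no ball $3B$ of class $i$. Since $\det Y=\prod(1+\inn{\xi_i,v_i})$, estimate \eqref{det} follows from Lemma~\ref{local}.

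The choice of the numbers $a_B$ gives, with $C=C(n)$,
\begin{equation}\label{cross}
\abs{\xi_j}\le C\sqrt{\eta t},\qquad\abs{\zeta_i}\abs{\xi_j}\le C\eta t\quad\text{for }i>j.
\end{equation}
Write $AA^T=\sigma^2I+P$, where $\sigma$ is the least singular value of $A$. Then $P\ge0$, $Pv_i=O(\delta)$, and
\[
\abs{YA}^2=\sigma^2\abs Y^2+\tr(YPY^T).
\]
Expand $Y$ into products of the factors $v_i\otimes\xi_i$ and $\zeta_i\otimes v_i$. Each factor has norm at most $C(n,L,\eta)\sqrt t$ and trace at most $2t$. Hence $\abs Y^2\le n+St$ with $S=S(n,\beta,\eta)$.

A product whose rightmost factor is $\zeta_i\otimes v_i$ contributes $O(\delta)$ to $YP$. By \eqref{cross}, the other products of length at least two have a sum $Z'$ with $\norm{Z'}\le C\eta t$. So $YP=(I+Z)P+O(\delta)$, where $Z=\sum v_j\otimes\xi_j+Z'$ and $\norm Z^2\le C\eta t$. Since $\tr((v_j\otimes\xi_j)P)=\inn{\xi_j,Pv_j}=O(\delta)$, we get
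\[
\tr(YPY^T)=\tr P+2\tr(ZP)+\tr(ZPZ^T)+O(\delta)\le(1+C\eta t)\tr P+O(\delta).
\]
Now \eqref{hs} follows, because $\abs A^2=n\sigma^2+\tr P$ and $\sigma^2\le(\det A)^{2/n}$.
\end{proof}

\section{Nested open sets}\label{nested}

We keep $\beta\in(0,1)$ fixed. The level sets of our weights will be nested in the following quantitative sense.

\begin{definition}
For bounded open sets $\Omega'\subset\Omega$, write $\Omega'\prec_\theta\Omega$ if
\[
\int_{\Omega'\cap B(x,d_\Omega(x)/2)}d_{\Omega'}(z)^{-\beta}\,dz\le\theta\,d_\Omega(x)^{n-\beta}\qquad\text{for all }x\in\Omega.
\]
The \emph{counting function} of a chain $\Omega_0\supset\dots\supset\Omega_N$ is $u=\sum_{j=1}^N1_{\Omega_j}$.
\end{definition}

\begin{theorem}\label{chain}
Let $\Omega_0\supset\dots\supset\Omega_N$ be bounded open sets with counting function $u$. Suppose that
\begin{equation}\label{decay}
\Omega_i\prec_{Me^{-a(i-j)}}\Omega_j\qquad\text{for all }i>j.
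\end{equation}
If $0<\tau<a$, then $e^{\tau u}$ is comparable to a quasiconformal Jacobian, with constants depending only on $n,\beta,a,\tau,M$.
\end{theorem}

Two lemmas are needed. Given $H\ge n$, call a smooth map $g\colon\Omega\to\R^n$ \emph{admissible on $\Omega$} if
\[
e^{-2}\le J_g\le e,\qquad\abs{Dg}^2\le H,\qquad\abs{D^2g}\le1/d_\Omega.
\]

\begin{lemma}\label{stage}
There are $b,\theta\in(0,1)$, $H\ge n$ and $K\ge1$, depending only on $n$ and $\beta$, with the following property. If $\Omega'\prec_\theta\Omega$ and $g$ is admissible on $\Omega$, then there is a $K^2$-bi-Lipschitz homeomorphism $\Theta$ of $\R^n$, equal to the identity outside $\Omega$, such that $e^{-b/n}g\circ\Theta$ is admissible on $\Omega'$.
\end{lemma}

\begin{proof}
The constants are chosen in the following order. Let $R=4^{8n/\beta}$ and $\eta=1/(32nRC_0)$. Take $S$ and $t_0$ from Proposition~\ref{step}, decreasing $t_0$ so that $C_0t_0\le1/2$. Put $b=t_0/(16R)$, so that $C_0\eta t_0=b/(2n)$. Choose $H\ge n$ with
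\begin{equation}\label{H}
e^{b/(2n)}(H+Se^2+1)\le e^{2b/n}H.
\end{equation}
Choose $K$ so that $\norm A,\norm{A^{-1}}\le K$ whenever $\abs A^2\le eH$ and $\det A\ge e^{-3}$. Finally, $h$ and then $\theta$ will be sufficiently small.

Write $d=d_\Omega$, $d'=d_{\Omega'}$, and for $k\ge1$ put
\[
h_k=h^k,\qquad\delta_k=h_k^c,\qquad r_k=h^{1+k(k-1)/2},\qquad\ell_k=r_kd.
\]
Then $\ell_{k+1}=h_k\ell_k$, $r_k\le h_k$ and $\delta_k^2\le\delta_{k+1}$.

\emph{Step $1$. The sets to be stretched.}
Let $\nu$ be the measure with density $(d')^{-\beta}1_{\Omega'}$, and define
\[
m_k(x)=\frac{\nu(B(x,\ell_k(x)))}{r_k^nd(x)^{n-\beta}},\qquad E_k=\{x\in\Omega\colon m_{k+1}(x)>h_k^{-\beta/2}m_k(x)\}.
\]
If $B'=B(z,\ell_k(z)/10)$ and $x\in E_k\cap B'$, then $B(x,\ell_{k+1}(x))$ lies in $2B'$ and has $\nu$-measure greater than $h_k^{n-\beta/2}\nu(2B')$. At most $h_k^{\beta/2-n}$ such balls can be disjoint. Hence, for every $z\in\Omega$, the set $E_k\cap B(z,2\ell_k(z))$ is covered by $Ch_k^{\beta/2-n}$ balls of radius $\ell_{k+1}(z)$. Put
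\[
\chi_k=\big(1-\delta_k^4\dist(\cdot,E_k)/\ell_{k+1}\big)_+,\qquad F_k=\{\chi_k>0\}.
\]
Then $\abs{\nabla\chi_k}\le2\delta_k^4/\ell_{k+1}$. Since $C\delta_k^{-4n}h_k^{\beta/2}\le h_k^{\beta/4}$, the set $F_k$ satisfies (c) of Proposition~\ref{step} with $h_k,\ell_k$ in place of $h,\ell$.

\emph{Step $2$. The intensities.}
Define nonnegative functions on $\Omega$ by
\[
u_1=\tfrac14,\qquad u_{k+1}=\min\big\{\tfrac12(1+R\chi_k)u_k,\ 1-u_1-\dots-u_k\big\}.
\]
Clearly $\sum u_k\le1$. We have $\abs{\nabla u_k}\le\delta_k/\ell_k$ by induction, because $\delta_k/\ell_k$ increases with $k$ and
\[
\abs{\nabla u_{k+1}}\le(R+k)\delta_k/\ell_k+R\delta_k^4/\ell_{k+1}\le\delta_{k+1}/\ell_{k+1}.
\]

Fix $x\in\Omega'$. Since $\nu(B(x,d'(x)/2))\ge C^{-1}d'(x)^{n-\beta}$, we have $(d'(x)/d(x))^{n-\beta}\le C\theta$. Thus the integer $j=j(x)$ defined by
\[
\ell_{j+2}(x)<d'(x)\le\ell_{j+1}(x)
\]
is as large as we wish if $\theta$ is small. We claim that
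\begin{equation}\label{spent}
u_k(x)=0\quad\text{for }k>j,\qquad\sum_k\chi_k(x)u_k(x)\ge\frac1{2R}.
\end{equation}
Indeed, $m_1(x)\le\theta h^{-n}\le1$, whereas
\[
m_j(x)\ge C^{-1}r_{j+2}^{n-\beta}r_j^{-n}\ge h^{1+n(2j+1)}r_j^{-\beta}.
\]
Let $\mathcal N$ be the number of $k<j$ with $x\in E_k$. As $m_{k+1}\le h_k^{-n}m_k$ always, taking logarithms to base $1/h$ gives
\[
\beta\frac{j(j-1)}2-n(2j+1)-1\le\frac\beta2\cdot\frac{j(j-1)}2+nj\mathcal N.
\]
So $\mathcal N\ge\beta j/(8n)$ when $j$ is large. If $u_1+\dots+u_j<1$ at $x$, then $u_2,\dots,u_j$ are all given by the first entry of the minimum. This gives $u_j(x)\ge2^{-j-1}R^{\mathcal N}\ge1$, a contradiction. Hence $u_1+\dots+u_j=1$ at $x$, which proves the first part of \eqref{spent}. Summing the inequalities $u_{k+1}\le\frac12(1+R\chi_k)u_k$ gives $1\le\frac14+\frac12+\frac R2\sum\chi_ku_k$, which is the second part.

\emph{Step $3$. The iteration.}
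Put $T=t_0\min\{1,(-\log J_g)_+\}$ and $t_k=Tu_k$. Since $\abs{\nabla T}\le C/d$, we have $\abs{\nabla t_k}\le\delta_k/\ell_k$. Let $g_1=g$ and $g_{k+1}=g_k\circ\Phi_k$, where $\Phi_k$ is given by Proposition~\ref{step} with the data $h_k,\ell_k,g_k,t_k,F_k$. Take $h$ so small that the errors $O(\delta_k)$ in \eqref{det} and \eqref{hs} sum to at most $b/(2n)$. Since $\sum t_k\le T\le t_0$, induction and \eqref{H} give, throughout $\Omega$,
\begin{equation}\label{bounds}
-\frac bn\le\log\frac{J_{g_k}}{J_g}\le C_0T+\frac bn,\qquad\abs{Dg_k}^2\le e^{2b/n}H,\qquad\abs{D^2g_k}\le\frac{\delta_k}{\ell_k}.
\end{equation}
In particular $e^{-3}\le J_{g_k}\le e^2$, and hypothesis (a) holds at every step.

The maps $\Theta_k=\Phi_1\circ\dots\circ\Phi_{k-1}$ extend by the identity to homeomorphisms of $\R^n$. As $g_k=g\circ\Theta_k$, we have $\norm{D\Theta_k},\norm{(D\Theta_k)^{-1}}\le K^2$ in $\Omega$. So the extensions are $K^2$-bi-Lipschitz. Let $\Theta$ be the uniform limit of a subsequence.

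Let $x\in\Omega'$ and $j=j(x)$. By \eqref{spent} and the local boundedness of $j(\cdot)$, we have $g\circ\Theta=g_{j+1}$ near $x$. By \eqref{bounds}, the map $e^{-b/n}g_{j+1}$ satisfies the last two conditions of admissibility on $\Omega'$ at $x$. The logarithm of its Jacobian at $x$ is $\log J_g+\Delta-b$, where by \eqref{det} and \eqref{spent}
\[
T/(8R)-b/n\le\Delta\le C_0T+b/n.
\]
If $\log J_g\le-1$, then $T=t_0$ and $\Delta\ge b$; otherwise $\log J_g+\Delta-b\ge-1-2b$. If $\log J_g\ge0$, then $T=0$ and $\Delta\le b$; otherwise $\log J_g+\Delta-b\le C_0t_0$. In all cases $\log J_g+\Delta-b\in[-2,1]$.
\end{proof}

From now on $b$ and $\theta$ are as in Lemma~\ref{stage}. We may assume that $\theta$ is smaller than any given constant depending on $n$.

\begin{lemma}\label{insert}
There is $C_1=C_1(n,\beta)\ge2$ such that if $\Omega'\prec_{(\theta/C_1)^k}\Omega$ for an integer $k\ge1$, then there are open sets $\Omega'=G_k\prec_\theta\dots\prec_\theta G_0=\Omega$.
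\end{lemma}

\begin{proof}
By induction it suffices to show that $\Omega'\prec_{\varepsilon\theta/C_1}\Omega$, with $\varepsilon\le1$, implies $\Omega'\prec_\theta G\prec_\varepsilon\Omega$ for some $G$. Let $d,d',\nu$ be as above. Let $\mathcal F$ be the family of balls $B(x,r)$ with $x\in\Omega$, $r\le d(x)/2$ and $\nu(B(x,r))>\theta r^{n-\beta}$. If $C_1$ is large, these satisfy $r\le d(x)/100$. Vitali's lemma gives disjoint balls $B_i\in\mathcal F$, of radii $r_i$, such that $G=\bigcup9B_i\subset\Omega$ contains $3B$ for every $B\in\mathcal F$.

For $x\in\Omega'$ we have $B(x,d'(x)/2)\in\mathcal F$, since $\theta$ is small. Thus $\Omega'\subset G$. For $x\in G$ the ball $B(x,d_G(x)/2)$ is not in $\mathcal F$, since its triple is not contained in $G$. Thus $\Omega'\prec_\theta G$.

Finally, if $x\in\Omega$ and $9B_i$ meets $W=B(x,d(x)/2)$, then $B_i\subset\frac32W$. Summing over these $i$ and using $\beta<1$, we get
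\[
\int_{G\cap W}d_G^{-\beta}\le\sum\int_{9B_i}d_{9B_i}^{-\beta}\le C\sum r_i^{n-\beta}\le\frac C\theta\,\nu\big(\tfrac32W\big)\le\frac{C'\varepsilon}{C_1}\,d(x)^{n-\beta}.
\]
It remains to take $C_1\ge C'$.
\end{proof}

We will use the following standard facts \cite{He01,Va71}. A $K$-quasiconformal mapping $f$ of $\R^n$ and its inverse are quasisymmetric, and they obey the chain rule and the change of variables formula. In particular, with constants depending on $n$ and $K$,
\begin{equation}\label{qs}
\abs{f(x)-f(y)}^n\approx\int_{B(x,\abs{x-y})}J_f.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{chain}]
\emph{Step $1$. The model case.}
Suppose first that $\Omega_{j+1}\prec_\theta\Omega_j$ for all $j$. Start with $f_0=\id$. Lemma~\ref{stage} gives maps $f_{j+1}=f_j\circ\Theta_j$ such that $e^{-jb/n}f_j$ is admissible on $\Omega_j$ for each $j$. The map $f_N$ is bi-Lipschitz and sense-preserving. It is the identity off $\Omega_0$, and it agrees with $f_j\circ\Theta_j$ on $\Omega_j\setminus\Omega_{j+1}$. Hence all singular values of $Df_N$ are comparable to $e^{bu/n}$ a.e. So $e^{bu}$ is comparable to a quasiconformal Jacobian, with constants depending only on $n$ and $\beta$.

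\emph{Step $2$. Small exponents.}
Put $\Lambda=\log(C_1/\theta)$ and $c_*=b/(2\Lambda)$. We prove the theorem for $\tau\le c_*a$. Let $k$ be a large integer, $\omega=kb/\tau$, and $j_l=\lfloor l\omega\rfloor$. Since $a\omega\ge2k\Lambda$, we can choose $k$ so that $\omega\ge2$ and $Me^{-a(\omega-1)}\le e^{-k\Lambda}$. By Lemma~\ref{insert}, each pair of consecutive sets $\Omega_{j_l}\supset\Omega_{j_{l+1}}$ is joined by a chain of $k$ links $\prec_\theta$. The counting function $\tilde u$ of the combined chain satisfies $\abs{b\tilde u-\tau u}\le C(k,\tau)$. Step~1 now applies. Note that $c_*$ does not depend on $M$.

\emph{Step $3$. Transport of the hypothesis.}
Suppose that $f$ is quasiconformal and $J_f\approx e^{\sigma u}$, where $0\le\sigma\le\tau$. We show that the sets $f(\Omega_j)$ satisfy \eqref{decay} with $a-\tau$ in place of $a$. The new $M$ depends only on the data of the theorem and the constants of $f$.

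Write $d_j=d_{\Omega_j}$ and $\tilde d_j=d_{f(\Omega_j)}$. Let $x\in\Omega_j$ and $W=B(x,d_j(x)/2)$. By \eqref{decay}, $\abs{\Omega_i\cap W}\le Ce^{-a(i-j)}\abs W$ for $i>j$. Hence $\int_WJ_f\approx e^{\sigma j}\abs W$, and quasisymmetry gives
\[
\tilde d_j(f(x))\approx e^{\sigma j/n}d_j(x).
\]
Use this for both $i$ and $j$, together with $d_l\le d_i$ for $l\ge i$. For $i>j$ we find
\begin{align*}
\int_{f(\Omega_i\cap W)}\tilde d_i^{-\beta}&\le Ce^{-\sigma\beta i/n}\sum_{l\ge i}e^{\sigma l}\int_{\Omega_l\cap W}d_l^{-\beta}
\le Ce^{\sigma i(1-\beta/n)}e^{-a(i-j)}d_j(x)^{n-\beta}\\
&\le Ce^{-(a-\tau)(i-j)}\tilde d_j(f(x))^{n-\beta}.
\end{align*}
By quasisymmetry, every $z$ in the preimage of $B(f(x),\tilde d_j(f(x))/2)$ satisfies $\abs{z-x}\le C\min\{d_j(x),d_j(z)\}$. So this preimage is covered by boundedly many balls $B(z,d_j(z)/2)$ with $d_j(z)\approx d_j(x)$. The assertion follows.

\emph{Step $4$. The full range.}
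Choose an integer $k$ with $\tau/k\le c_*(a-\tau)$. Suppose that $J_f\approx e^{l\tau u/k}$ for some $0\le l<k$; for $l=0$ take $f=\id$. By Steps~2 and~3 there is a quasiconformal mapping $\tilde f$ with $J_{\tilde f}\circ f\approx e^{\tau u/k}$. Then $J_{\tilde f\circ f}\approx e^{(l+1)\tau u/k}$. After $k$ repetitions the proof is complete.
\end{proof}

\section{Level sets of $A_1$ weights}\label{weights}

\begin{proof}[Proof of Theorem~\ref{main}]
Constants depend only on the data in the statement. Put $\phi=\log w$. The $A_1$ condition gives, for every cube $Q$,
\begin{equation}\label{a1}
\essinf_Q\phi\le\phi_Q\le\log w_Q\le\essinf_Q\phi+C.
\end{equation}
Fix a large cube $R_0=[-\rho,\rho]^n$, and multiply $w$ by a constant so that $\phi_{R_0}=0$. We work with dyadic subcubes $Q$ of $R_0$, with side length $\ell(Q)$ and parent $\widehat Q$. By \eqref{a1} there is $\Lambda>1$ such that $\abs{\phi_Q-\phi_{\widehat Q}}\le\Lambda-1$.

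\emph{Step $1$. Stopping cubes.}
Let $\Ss_0=\{R_0\}$. For $j\ge1$, let $\Ss_j$ consist of the maximal dyadic subcubes $Q$ of the cubes $R\in\Ss_{j-1}$ such that
\[
\phi_Q>\Lambda j+1-\big(\ell(Q)/\ell(R)\big)^{\alpha/2}.
\]
By induction, $Q\ne R$, and $\phi_{Q'}\le\Lambda(j+1)$ for every dyadic cube $Q'$ that contains a cube of $\Ss_j$. Maximality gives
\begin{equation}\label{jump}
\phi_Q-\phi_{\widehat Q}\ge(2^{\alpha/2}-1)\big(\ell(Q)/\ell(R)\big)^{\alpha/2}.
\end{equation}
Let $\Omega_j$ be the union of the interiors of the cubes $3Q$, $Q\in\Ss_j$. These sets decrease. We have $\phi\ge\Lambda j-C$ a.e.\ on $\Omega_j$ by \eqref{a1}, and $\phi\le\Lambda j+1$ a.e.\ on $R_0\setminus\Omega_j$. So for every $N$, the counting function $u$ of $\Omega_0\supset\dots\supset\Omega_N$ satisfies
\begin{equation}\label{count}
e^{\Lambda u}\approx\min\{w,e^{\Lambda N}\}\qquad\text{a.e. on }R_0.
\end{equation}

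\emph{Step $2$. Verification of \eqref{decay}.}
Let $i>j$, $x\in\Omega_j$, $d=d_{\Omega_j}(x)$ and $W=B(x,d/2)$. Let $\mathcal Q$ be the family of cubes $Q\in\Ss_i$ such that $3Q$ meets $W$; we may assume that it is nonempty. If $Q\in\mathcal Q$ lies in $R\in\Ss_j$, then $3Q\subset2R$, and $d_{\Omega_j}\ge\ell(R)/2$ on $2R$. Therefore $\ell(R)\le3d$. A ball $B=B(x,Cd)$ thus contains all these cubes $R$. It also contains a dyadic cube $Q'$ of side comparable to $d$ that contains one of them. Since $\phi_{Q'}\le\Lambda(j+1)$, we get $w_B\le Ce^{\Lambda j}$.

Let $V_\ell$ be the total measure of the cubes of side $\ell$ in $\mathcal Q$. Averaging \eqref{smooth} over $\abs h\le2\sqrt n\,\ell$ gives
\[
\sum_{Q\in\mathcal Q,\ \ell(Q)=\ell}\abs Q\,\abs{\phi_Q-\phi_{\widehat Q}}\le C(\ell/d)^\alpha d^n.
\]
The cube of $\Ss_{i-1}$ that contains $Q$ has side at most $3d$. So \eqref{jump} yields
\[
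V_\ell\le C(\ell/d)^{\alpha/2}d^n.
\]
On the other hand, $w$ satisfies a reverse H\"older inequality $(w^q)_B\le C(w_B)^q$ for some $q>1$ \cite[Ch.~V]{St93}. Since $w_Q>e^{\Lambda i}$ for $Q\in\Ss_i$, it follows that
\[
V_\ell\le Ce^{-q\Lambda(i-j)}d^n.
\]
Choose $\varepsilon\in(0,1)$ with $(1-\varepsilon)q>1$, and put $a=(1-\varepsilon)q\Lambda$ and $\beta=\varepsilon\alpha/4$. A weighted geometric mean of the two bounds is $V_\ell\le C(\ell/d)^{2\beta}e^{-a(i-j)}d^n$. Summing over dyadic $\ell\le3d$, we obtain
\[
\int_{\Omega_i\cap W}d_{\Omega_i}^{-\beta}\le C\sum_{Q\in\mathcal Q}\ell(Q)^{n-\beta}=C\sum_\ell\ell^{-\beta}V_\ell\le Ce^{-a(i-j)}d^{n-\beta}.
\]
This is \eqref{decay} with $a>\Lambda$.

\emph{Step $3$. Passage to the limit.}
Apply Theorem~\ref{chain} with $\tau=\Lambda$, and undo the normalization of $w$ by a dilation of the target. By \eqref{count}, taking $N$ large, we get for every $\rho$ a $K$-quasiconformal mapping $f_\rho$ with $f_\rho(0)=0$ and
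\[
\min\{w,\rho\}\le CJ_{f_\rho},\qquad J_{f_\rho}\le Cw\qquad\text{a.e. on }[-\rho,\rho]^n.
\]
Here $K$ and $C$ do not depend on $\rho$. By \eqref{qs} and compactness, a sequence $f_{\rho_k}$ with $\rho_k\to\infty$ converges locally uniformly to a quasiconformal mapping $f$ with controlled dilatation. Passing to the limit in \eqref{qs} gives $\int_BJ_f\approx\int_Bw$ for every ball $B$. Hence $J_f\approx w$ a.e.
\end{proof}

\begin{question}
Theorem~\ref{main} does not characterize the $A_1$ weights that are comparable to quasiconformal Jacobians. Does it remain true if the power in \eqref{smooth} is replaced by a modulus of continuity that decays more slowly than every power?
\end{question}

\section{Riesz potentials and snowflakes}\label{apps}

\begin{proof}[Proof of Theorem~\ref{riesz}]
Write $s=n-\gamma$ and $U=\Ri_\gamma\mu$. For $B=B(x_0,r)$, split $U=U_1+U_2$, where $U_1$ is the potential of $\mu_1=\mu|_{4B}$. Put
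\[
m_B=r^{-s}\mu(4B)+U_2(x_0),
\]
which is finite because $U\not\equiv\infty$. On $2B$ we have $U\ge m_B/C$, $U_2\le Cm_B$ and $\abs{\nabla U_2}\le Cm_B/r$. Let $\alpha=\min\{\gamma,1\}/2$. For $\abs h\le r$, splitting the integral at $\abs x=2\abs h$ gives
\[
\int_{B(0,5r)}\big\lvert\abs{x+h}^{-s}-\abs x^{-s}\big\rvert\,dx\le C(\abs h/r)^\alpha r^\gamma.
\]
Hence the average of $\abs{U(x+h)-U(x)}$ over $B$ is at most $C(\abs h/r)^\alpha m_B$. Since $U\ge m_B/C$ on $2B$, every positive power of $U$ satisfies \eqref{smooth}. By Theorem~\ref{main}, it suffices to decide when $U^p\in A_1$.

For $x\in B$ we have
\[
U_1(x)\le C\sum_{k\ge0}(2^{-k}r)^{-s}\mu_1(B(x,5\cdot2^{-k}r)).
\]
The function $\mu_1(B(x,5\cdot2^{-k}r))$ has average at most $C2^{-kn}\mu(4B)$ over $B$. It is bounded by $C2^{-k\varepsilon}\mu(4B)$ on $B$. Here $\varepsilon=0$ in general, and for doubling $\mu$ we can take $\varepsilon>0$ by the reverse doubling property. So for $p\ge1$,
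\[
\big((U_1^p)_B\big)^{1/p}\le Cm_B\sum_{k\ge0}2^{k(s-(n+\varepsilon(p-1))/p)}.
\]
The series converges if $p<n/s$, and also if $p=n/s$ and $\varepsilon>0$. In these cases $U^p\in A_1$. The case $p<1$ follows from $p=1$ by Jensen's inequality. This proves (i) and (ii).

If $U^p\in A_\infty$, then the reverse Jensen inequality for $A_\infty$ weights and the fact that $U\in A_1$ give
\[
(U^p)_B\le C\exp\big(p(\log U)_B\big)\le C(U_B)^p\le C\essinf_BU^p.
\]
So Theorem~\ref{main} applies. Conversely, quasiconformal Jacobians belong to $A_\infty$ by Gehring's theorem \cite{Ge73}.

For a point mass, $U^p=\abs x^{-sp}$ is not locally integrable when $p\ge n/s$. For the doubling measure $\abs x^{\varepsilon-n}dx$ with $0<\varepsilon<s$, the potential is a multiple of $\abs x^{\varepsilon-s}$. Its $p$th power is not locally integrable if $p>n/s$ and $\varepsilon$ is small.
\end{proof}

\begin{remark}\label{mono}
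Let $\gamma\le n-1$ and let $\mu$ be length measure on a segment $I$. Then $\Ri_\gamma\mu(x)\to\infty$ uniformly as $x\to I$. Suppose that $J_f\approx(\Ri_\gamma\mu)^p$. If $p>0$, then \eqref{qs} shows that $f(I)$ is not rectifiable. Thus $f$ cannot be $\delta$-monotone, since the inequality $\inn{f(x)-f(y),x-y}\ge\delta\abs{f(x)-f(y)}\abs{x-y}$ forces segments to have rectifiable images. If $p<0$, then \eqref{qs} makes $f$ constant on $I$, which is impossible. So for $\gamma\le n-1$, the real exponents that work for all $\mu$ are exactly $0\le p<n/(n-\gamma)$. We do not treat negative exponents when $\gamma>n-1$.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{snow}]
Suppose that $\dim_AE<s<\vartheta n$, and let $D=\dist(\cdot,E)$. For every ball $B$ of radius $r$ and $0<\varepsilon\le1$, the definition of the Assouad dimension gives $\abs{\{x\in B\colon D(x)<\varepsilon r\}}\le C\varepsilon^{n-s}r^n$. Hence
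\begin{equation}\label{dist}
(D^{-\kappa})_B\le C_\kappa r^{-\kappa}\qquad\text{for }0<\kappa<n-s.
\end{equation}
Let $w=D^{-n(1-\vartheta)}$. If $2B$ meets $E$, then $D\le3r$ on $B$, and \eqref{dist} gives $w_B\approx\essinf_Bw\approx r^{-n(1-\vartheta)}$. On the other balls $w$ is comparable to a constant. Thus $w\in A_1$. For $0<\alpha<\min\{1,n-s\}$ we have
\[
\abs{\log D(x+h)-\log D(x)}\le C\abs h^\alpha\big(D(x)^{-\alpha}+D(x+h)^{-\alpha}\big),
\]
so \eqref{smooth} follows from \eqref{dist}. Let $f$ be given by Theorem~\ref{main}. By \eqref{qs}, $\abs{f(x)-f(y)}^n\approx\abs{x-y}^{\vartheta n}$ for $x,y\in E$.

Conversely, suppose that such an $f$ exists. Then $\dim_AE=\vartheta\dim_Af(E)<n$. A subset of $\R^n$ has Assouad dimension less than $n$ if and only if it is porous \cite{Lu98}, and quasiconformal mappings of $\R^n$ preserve porosity \cite{Va87}. Hence $\dim_Af(E)<n$, that is, $\dim_AE<\vartheta n$.
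\end{proof}

\end{document}
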